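\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\P{\mathcal{P}}
\def\N{\mathcal{N}}
\def\sa{\mathsf{a}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[The singular set for controlled diffusions]{The singular set in optimal stopping and switching of controlled diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundary in the optimal stopping problem for a controlled diffusion. The Bellman operator is uniformly elliptic, has H\"older coefficients, and need not be differentiable in the Hessian. We show that the blow-up at every singular point is unique, that the top stratum of the singular set lies locally in a $C^{1,\alpha}$-hypersurface, and that the other strata lie locally in $C^{1,\log^\eps}$-manifolds. The same holds for optimal switching between two controlled regimes. The proof uses neither monotonicity formulae nor linearization at the blow-up.
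\end{abstract}

\maketitle

\section{Introduction}

In the \textit{optimal stopping problem for a controlled diffusion}, a player steers a diffusion process and chooses when to stop it and collect a payoff $\varphi$. The value function $v$ satisfies
\begin{equation}\label{Stop}
\max\{\B v,\ \varphi-v\}=0\quad\text{in }\Omega\subset\R^d,
\end{equation}
where $\B$ is the \textit{Bellman operator}
\[
\B v=\sup_{\sa}\big\{\tr(A_\sa(x)D^2v)+b_\sa(x)\cdot\nabla v-c_\sa(x)v+f_\sa(x)\big\},
\]
and $\sa$ ranges over the controls. See Krylov \cite{K1}. The \textit{free boundary} $\Gamma=\Omega\cap\partial\{v>\varphi\}$ separates the states where the player continues from those where the player stops.

For $\B=\Delta$ this is the classical obstacle problem. Caffarelli \cite{C1,C3} divided its free boundary into a smooth part and a set of \textit{singular points}, where $v-\varphi$ resembles a quadratic polynomial. He proved that this polynomial is unique and that the singular points lie in $C^1$-manifolds. The theory was refined by Weiss \cite{W}, Monneau \cite{M}, Colombo-Spolaor-Velichkov \cite{CSV} and Figalli-Serra \cite{FSe}. It was extended to linear operators in divergence form by Focardi-Gelli-Spadaro \cite{FGS} and Andreucci-Focardi \cite{AF}. All these works use monotonicity formulae.

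For convex nonlinear operators, the smooth part of the free boundary was treated by Lee \cite{L}, Figalli-Shahgholian \cite{FSh} and Indrei-Minne \cite{IM}. The singular set was first described by Savin-Yu \cite{SY1,SY2}. They consider operators $F(D^2u)$ with H\"older continuous derivatives, and they point out that their analysis depends on the differentiability of $F$.

This leaves out the control problem, since a supremum of linear operators has corners where the optimal control changes. The corners can sit exactly at the blow-ups. For instance, Pucci's maximal operator fails to be differentiable at every matrix with a kernel, and hence at every blow-up in a stratum of positive dimension. For such operators, even the uniqueness of blow-ups appears to have been open.

In this work we describe the singular set for general uniformly elliptic Bellman operators. We assume that $d\ge2$ and that, for some $0<\lambda\le\Lambda$ and $\alpha_0\in(0,1)$,
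\begin{equation}\label{Assume}
\begin{cases}
\lambda I\le A_\sa\le\Lambda I,\\
A_\sa,b_\sa,c_\sa,f_\sa\text{ are bounded in $C^{\alpha_0}$ uniformly in $\sa$},\\
\varphi\in C^{2,\alpha_0},\text{ and }\B\varphi<0\text{ on }\Gamma.
\end{cases}
\end{equation}
The last inequality is the counterpart of the usual condition $\Delta\varphi<0$. Solutions belong to $W^{2,d}_{loc}$ and satisfy the equation almost everywhere.

We call $x_0\in\Gamma$ \textit{regular} if, near $x_0$ and in suitable coordinates, $\{v>\varphi\}$ is the epigraph of a Lipschitz function. The other points of $\Gamma$ form the \textit{singular set} $\Sigma$, which is relatively closed. Our main result is the following.

\begin{thm}\label{Main}
Let $v$ solve \eqref{Stop} under the assumptions \eqref{Assume}. For each $x_0\in\Sigma$ there is a non-zero homogeneous quadratic polynomial $p_{x_0}\ge0$ such that, for $x$ near $x_0$,
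\begin{equation}\label{Expansion}
|(v-\varphi)(x)-p_{x_0}(x-x_0)|\le C|x-x_0|^2\,\big|\log|x-x_0|\big|^{-\eps}.
\end{equation}
Let $\Sigma^k=\{x_0\in\Sigma:\dim\ker D^2p_{x_0}=k\}$.
\begin{enumerate}
\item For $0\le k\le d-2$, $\Sigma^k$ is locally contained in a $k$-dimensional $C^{1,\log^\eps}$-manifold.
\item For $x_0\in\Sigma^{d-1}$, the right-hand side of \eqref{Expansion} can be replaced by $C|x-x_0|^{2+\alpha}$. The set $\Sigma^{d-1}$ is locally contained in a $C^{1,\alpha}$-hypersurface.
\end{enumerate}
The positive constants $C,\eps,\alpha$ are locally uniform in $x_0$.
\end{thm}

By \eqref{Expansion}, the singular points are exactly the points of $\Gamma$ where the stopping region has density zero. So our definition agrees with the usual one, and for differentiable operators $F(D^2u)$ we recover the theorem of \cite{SY1}. We do not study the further smoothness of the regular part. For this, under stronger assumptions on the coefficients, see \cite{L,IM}.

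H\"older data arise naturally in \textit{optimal switching} (see Evans-Friedman \cite{EF} for uncontrolled regimes). With two controlled regimes and constant switching costs $k_1,k_2$, where $k_1+k_2>0$, the value functions solve
\begin{equation}\label{Switch}
\max\{\B_1v_1,\ v_2-k_1-v_1\}=0,\qquad \max\{\B_2v_2,\ v_1-k_2-v_2\}=0.
\end{equation}
Each obstacle now solves a Bellman equation, so the available theory only makes it $C^{2,\alpha}$, even when the coefficients are smooth.

\begin{cor}\label{Cor}
Let $(v_1,v_2)$ solve \eqref{Switch}, with the coefficients of $\B_1,\B_2$ as in \eqref{Assume}. Let $x_0\in\partial\{v_1>v_2-k_1\}$. Then $v_2$ is $C^{2,\alpha}$ near $x_0$. If $\B_1(v_2-k_1)(x_0)<0$, the conclusions of Theorem \ref{Main} hold near $x_0$ with $v=v_1$ and $\varphi=v_2-k_1$.
\end{cor}

The proof builds on the central idea of Savin-Yu \cite{SY1}. Let $u=v-\varphi$, and let $h$ solve the equation with the constraint removed. The gap $u-h$ is what makes the approximating parabola drift from one scale to the next. This gap is a subsolution of a linear equation for which the pure second derivatives of $u$ are supersolutions. Hence any drift comes with a gain in the convexity of $u$, and the total gain is finite.

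In \cite{SY1} this idea is carried out by linearizing the operator at the parabola and by differentiating the equation twice. Neither is possible here, and we proceed differently at three places.

Firstly, we must know that at a singular point the gap is no larger than the lack of convexity. We obtain this from a maximum principle for a function of three points, in the spirit of Korevaar \cite{Ko}. Two of the points lie on the graph of $u$ and the third lies on a lifted copy of $h$. If the gap is too large, this makes $u$ monotone in a cone of directions. The argument is the same for all strata.

Secondly, we have no Lipschitz estimate for $D^2h(0)$ in terms of $h$, so the Hessians at consecutive scales cannot be compared directly. Instead we treat the gaps as a summable perturbation of the contraction given by the Evans-Krylov theorem, following the perturbation method of Caffarelli \cite{C2}.

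Thirdly, we measure convexity and monotonicity by finite differences, with a step that shrinks slightly faster than the scale.

Section 2 contains the preliminary material. In Section 3 we prove estimates on convexity and monotonicity that hold at all free boundary points. Section 4 relates the gap to the gain in convexity at singular points, and Section 5 gives a faster gain in the top stratum. In Section 6 we iterate these estimates and prove the main result.

\section{Preliminaries and notations}

We first recall the elliptic theory that we use. We then put \eqref{Stop} in a normal form and introduce the quantity that measures the lack of convexity.

\subsection{Convex elliptic operators}
Let $\M^\pm$ be Pucci's operators with constants $\lambda,\Lambda$. An operator $G(M,x)$ is \textit{admissible} if it is convex in $M$ and
\[
\M^-(N)\le G(M+N,x)-G(M,x)\le\M^+(N)
\]
for all symmetric matrices $M,N$. The following two results can be found in \cite[Chapters 4, 6, 8]{CC}.

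\begin{thm}\label{EK}
Let $G$ be admissible, with $|G(0,x)|\le1$ and
\[
|G(M,x)-G(M,y)|\le(1+|M|)|x-y|^{\alpha_0}.
\]
If $G(D^2w,x)=0$ in $B_1$, then
\[
\|w\|_{C^{2,\alpha_1}(B_{1/2})}\le C(\|w\|_{L^\infty(B_1)}+1),
\]
where $C$ and $\alpha_1>0$ depend only on $d,\lambda,\Lambda,\alpha_0$. If $G$ is independent of $x$ and $G(0)=0$, the term $1$ can be dropped.
\end{thm}

\begin{thm}\label{WH}
There are $\eps_0\in(0,1]$ and $C$, depending only on $d,\lambda,\Lambda$, such that the following hold, with the differential inequalities understood in the viscosity sense.
\begin{enumerate}
\item If $w\ge0$ and $\M^-(D^2w)\le a$ in $B_4$ for a constant $a\ge0$, then
\[
\|w\|_{L^{\eps_0}(B_2)}\le C(\inf_{B_1}w+a).
\]
\item If $\M^+(D^2w)\ge0$ in $B_1$, then $\sup_{B_{1/2}}w\le C\|w^+\|_{L^{\eps_0}(B_1)}$.
\end{enumerate}
\end{thm}

We refer to (1) as the weak Harnack inequality. A $W^{2,d}_{loc}$ function that satisfies such an inequality almost everywhere also satisfies it in the viscosity sense. We use the Alexandrov-Bakelman-Pucci maximum principle for these functions without further comment.

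For admissible operators that are H\"older continuous in $x$, the Dirichlet problem in a ball with bounded right-hand side and continuous data has a continuous solution in $W^{2,d}_{loc}$. Solutions belong to $W^{2,p}_{loc}$ for all $p<\infty$, also in the presence of bounded lower order terms. See \cite{CCKS,Wi}.

\subsection{A normal form for the stopping problem}\label{Normal}
Let $u=v-\varphi$. Since $\B v=(\B\varphi)\chi_{\{u=0\}}$ is locally bounded, $v\in C^{1,\alpha_0}_{loc}$. Define
\[
B(M,x)=\sup_\sa\big\{\tr(A_\sa(M+D^2\varphi))+b_\sa\cdot\nabla v-c_\sa v+f_\sa\big\}.
\]
On $\Gamma$ we have $B(0,x)=\B\varphi(x)<0$. Near a point of $\Gamma$ we may therefore set $F(M,x)=1-B(M,x)/B(0,x)$. After a change of $\lambda,\Lambda$, this operator is admissible. Moreover $F(0,x)=0$ and
\begin{equation}\label{OP}
F(D^2u,x)=\chi_{\{u>0\}},\qquad u\ge0.
\end{equation}
We write $Z=\{u=0\}$. The Harnack inequality gives $u\le C\dist(\cdot,Z)^2$, and then Theorem \ref{EK} shows that $D^2u$ is locally bounded. See also \cite{IM}.

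So far the H\"older seminorm of $F(M,\cdot)$ grows linearly in $|M|$. We remove this growth by a truncation of the type used by Krylov \cite{K2}. Replace $F$ by
\[
\max\{F(M,x),\ \M^+_{\lambda/2,2\Lambda}(M)-K'\}
\]
with $K'$ large. The new operator is admissible for the constants $\lambda/2,2\Lambda$, which we rename $\lambda,\Lambda$. It agrees with $F$ at the Hessians of $u$, and it is independent of $x$ for large $|M|$.

After a translation and a dilation, we may thus assume that $u$ solves \eqref{OP} in $B_1$, that $F$ is admissible with $F(0,x)=0$, and that
\begin{equation}\label{Bounds}
|D^2u|\le C_0,\qquad |F(M,x)-F(M,y)|\le C_0|x-y|^{\alpha_0}
\end{equation}
for some $C_0\ge1$. Constants that depend only on $d,\lambda,\Lambda,\alpha_0,C_0$ are called \textit{universal}. Unless otherwise indicated, $c$ and $C$ denote positive universal constants.

\begin{defi}
For $0<t\le1/2$ we write $u\in\P(t)$ if $u$ solves \eqref{OP} in $B_{12}$ for an admissible operator with $F(0,x)=0$, and
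\[
0\in\partial\{u>0\},\qquad|D^2u|\le C_0,\qquad|F(M,x)-F(M,y)|\le t^4|x-y|^{\alpha_0}.
\]
\end{defi}

Let $\beta=\alpha_0/4$. If $u\in\P(t)$ and $\rho\le1$, then $u_\rho=\rho^{-2}u(\rho\,\cdot)\in\P(\rho^\beta t)$. For the solution in \eqref{Bounds}, there is a universal $r_*\le1/48$ such that
\[
u_{x_0,r}=r^{-2}u(x_0+r\,\cdot)\in\P(t_r),\qquad t_r=C_0^{1/4}r^\beta,
\]
whenever $x_0\in\Gamma\cap B_{3/4}$ and $r\le r_*$.

\subsection{Finite differences and the convexity defect}
Let $u\in\P(t)$. Choose measurably a subgradient $A(x)$ of $F(\cdot,x)$ at $D^2u(x)$, for example the one of least norm. Then $\lambda I\le A\le\Lambda I$, and $Lw=\tr(AD^2w)$ satisfies
\begin{equation}\label{Sub}
L(w-u)\le F(D^2w,x)-F(D^2u,x)\quad\text{a.e.}
\end{equation}
Taking $w=0$ gives $Lu\ge1$ in $\{u>0\}$. Taking a translate gives, wherever it is defined,
\begin{equation}\label{Translate}
L\big(w(\cdot+z)-u\big)\le Ct^4\ \text{ in }\{u>0\},\qquad\text{if }F(D^2w,x)\le1\text{ a.e.}
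\end{equation}
For $s>0$, $|\nu|\le2$ and $|\xi|=1$, let
\[
D_{s,\nu}u=\frac{u(\cdot+s\nu)-u}{s},\qquad \Delta_{s,\xi}u=\frac{u(\cdot+s\xi)+u(\cdot-s\xi)-2u}{s^2}.
\]
Both are non-negative on $Z$. We also have $|D_{s,\nu}u-\nu\cdot\nabla u|\le2C_0s$ and $|\Delta_{s,\xi}u|\le C_0$. By \eqref{Translate},
\begin{equation}\label{Differences}
L(D_{s,\nu}u)\le Ct^4/s,\qquad L(\Delta_{s,\xi}u)\le Ct^4/s^2\qquad\text{in }\{u>0\}.
\end{equation}

Let $\gamma=1/(4d\Lambda)$. Then $L(u-\gamma|x-x_0|^2)\ge1/2$ in $\{u>0\}$. This is Caffarelli's barrier \cite{C3}, which also drives \cite[Section 3]{SY1}. It yields the non-degeneracy estimate
\begin{equation}\label{Nondeg}
\sup_{B_\tau(x)}u\ge\gamma\tau^2\qquad\text{if }u(x)>0\text{ and }B_\tau(x)\subset B_{12}.
\end{equation}
The maximum principle in $B_R\cap\{u>0\}$ also gives the following lemma.

\begin{lem}\label{Barrier}
Let $x_0\in B_R$ and $a>0$. Let $W\in W^{2,d}(B_R)\cap C(\overline{B_R})$ satisfy $W\ge0$ on $Z\cap\overline{B_R}$,
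\[
LW\le a/2\ \text{ in }B_R\cap\{u>0\},\qquad W\ge a(u-\gamma|x-x_0|^2)\ \text{ on }\partial B_R.
\]
Then $W(x_0)\ge a\,u(x_0)$.
\end{lem}

\begin{defi}
The \textit{convexity defect} of $u$ in $B_R$ at step $s$ is
\[
\delta(u,s;R)=\sup\{(\Delta_{s,\xi}u(x))^-:\ x\in B_R,\ |\xi|=1\}.
\]
For $u\in\P(t)$ we write $\delta=\delta(u,t;10)$.
\end{defi}

We record two consequences of this definition. The first is
\begin{equation}\label{Tangent}
u(x+z)\ge u(x)+\nabla u(x)\cdot z-\tfrac12\delta|z|^2-2C_0t|z|\qquad\text{for }x,\,x+z\in B_{10}.
\end{equation}
To see this, restrict $u$ to the line through $x$ in the direction $\xi=z/|z|$ and convolve with $t^{-2}(t-|\cdot|)^+$. The result has second derivative $\Delta_{t,\xi}u\ge-\delta$, and its first derivative is within $C_0t$ of that of $u$.

For the second, let
\[
W_\xi=\Delta_{t,\xi}u+\delta.
\]
This is non-negative in $B_{10}$ and at least $\delta$ on $Z$. By \eqref{Differences}, $\min\{W_\xi,\delta\}$ is a viscosity supersolution of $\M^-(D^2w)\le Ct^2$ in all of $B_{10}$. The weak Harnack inequality gives
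\begin{equation}\label{Spread}
\inf_{B_1}W_\xi\ge c\,\delta\,\big|\{W_\xi\ge\delta/2\}\cap B_2\big|^{1/\eps_0}-Ct^2.
\end{equation}
Lower bounds on $W_\xi$ measure the gain in convexity, since
\begin{equation}\label{GainDef}
\delta(u,t;1)=\big(\delta-\inf_\xi\inf_{B_1}W_\xi\big)^+.
\end{equation}

\section{Improvement of convexity and monotonicity}

The results of this section hold at every free boundary point. We show that the convexity defect tends to zero at a uniform rate. We then show that approximate monotonicity at one small scale persists at all smaller scales.

The first lemma is a finite difference form of Caffarelli's almost convexity estimate \cite{C1}.

\begin{lem}\label{Slow}
There is a universal $\mu\ge2$ such that, for $u\in\P(t)$,
\[
\delta(u,t;1)\le\delta-c\,\delta^\mu+Ct^2.
\]
\end{lem}

\begin{proof}
Let $N=\lfloor1/t\rfloor$, so that $Nt\in[1/2,1]$. If $|x|\le c\sqrt\delta$ with $c$ small, then $u(x)\le C_0|x|^2/2$ gives $\Delta_{Nt,\xi}u(x)\ge-8u(x)\ge-\delta/4$. Thus
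\[
\sum_{|j|<N}\frac{N-|j|}{N^2}\,W_\xi(x+jt\xi)=\Delta_{Nt,\xi}u(x)+\delta\ge\tfrac34\delta.
\]
The weights add up to one, and $W_\xi\le2C_0$. Hence the indices with $W_\xi(x+jt\xi)\ge\delta/2$ have total weight at least $\delta/(8C_0)$. Integrating over $|x|\le c\sqrt\delta$, we find
\[
|\{W_\xi\ge\delta/2\}\cap B_2|\ge c\,\delta^{1+d/2}.
\]
The lemma follows from \eqref{Spread} and \eqref{GainDef}, with $c$ so small that $c\,\delta^\mu\le\delta$.
\end{proof}

To pass to the next scale we have to shorten the step. It is important that this does not multiply the defect by a constant.

\begin{lem}\label{Step}
There is a universal $\theta\in(0,1]$ such that, for $u\in\P(t)$ and $\rho\le1/20$,
\[
\delta(u_\rho,\rho^\beta t;10)\le\delta(u,t;1)+C_\rho t^\theta,
\]
where $C_\rho$ depends on $\rho$ and on universal constants.
\end{lem}

\begin{proof}
We may assume that $t$ is small. Let $t'=\rho^{1+\beta}t$ and $s=\sqrt t$. The left-hand side is at most $\delta(u,t';1/2)$.

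If $x\in B_1$ and $\dist(x,Z)\ge s$, Theorem \ref{EK} gives $[D^2u]_{C^{\alpha_1}(B_{s/2}(x))}\le Cs^{-\alpha_1}$. Hence $|\Delta_{t,\xi}u(x)-\Delta_{t',\xi}u(x)|\le C_1t^{\alpha_1/2}$. Therefore
\[
g=\big(\Delta_{t',\xi}u+\delta(u,t;1)+C_1t^{\alpha_1/2}\big)^-
\]
vanishes in $B_1$ outside $\{0<\dist(\cdot,Z)<s\}$. Also $0\le g\le C_0$, and \eqref{Differences} gives $\M^+(D^2g)\ge-C_\rho t^2$ in $B_1$ in the viscosity sense.

Let $x\in B_{1/2}$ with $g(x)>0$, and let $Cs\le\tau\le1/8$ with $C$ large. By \eqref{Nondeg} and the bound $u\le C_0\dist(\cdot,Z)^2$, the ball $B_\tau(x)$ contains a ball of radius $c\tau$ at distance at least $s$ from $Z$. There $g=0$. The weak Harnack inequality, applied to $\sup_{B_{4\tau}(x)}g-g$, gives
\[
\sup_{B_\tau(x)}g\le(1-c)\sup_{B_{4\tau}(x)}g+C_\rho t^2\tau^2.
\]
Iterating from $\tau=1/8$ down to $\tau\sim s$, we get $g(x)\le Cs^c+C_\rho t^2$.
\end{proof}

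For the solution in \eqref{Bounds} and a fixed $x_0\in\Gamma\cap B_{3/4}$, write $\delta(r)=\delta(u_{x_0,r},t_r;10)$.

\begin{prop}\label{Log}
For $r\le r_*$ we have $\delta(r)\le C|\log r|^{-\eps}$, where $\eps=1/(\mu-1)$.
\end{prop}

\begin{proof}
Fix $r'\in(r_*/20,r_*]$ and let $\delta_k=\delta(20^{-k}r')$. The two lemmata give
\[
\delta_{k+1}\le\delta_k-c\,\delta_k^\mu+C\,20^{-\beta\theta k}.
\]
We check by induction that $\delta_k\le s_k:=C_2(k+1)^{-\eps}$ for a large universal $C_2\ge C_0$. If $\delta_k\le s_k/4$, then $\delta_{k+1}\le s_k/2\le s_{k+1}$. Otherwise
\[
\delta_{k+1}\le s_k-c\,4^{-\mu}C_2^\mu(k+1)^{-1-\eps}+C\,20^{-\beta\theta k}\le s_k-C_2(k+1)^{-1-\eps}\le s_{k+1}.\qedhere
\]
\end{proof}

We turn to monotonicity. Let $\kappa=\gamma/8$. For $|\nu|\le2$ and $0<a\le1$, we say that $u\in\P(t)$ is \textit{$(\nu,a)$-monotone} if
\[
\nu\cdot\nabla u\ge a(u-\kappa)\quad\text{in }B_1.
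\]

\begin{lem}\label{Mono}
There is a universal $c_1\in(0,1)$ with the following property. For each $\rho\le1/20$ there is $c_\rho>0$, depending on $\rho$ and on universal constants, such that if $u\in\P(t)$ is $(\nu,a)$-monotone with $t\le c_\rho a$ and $\delta\le c_\rho$, then
\begin{enumerate}
\item $D_{s,\nu}u\ge a\,u$ in $B_{1/2}$ for all $s\in[t^2,t]$;
\item $u_\rho$ is $(\nu,c_1a)$-monotone.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s\in[t^2,t]$ and $x_0\in B_{1/2}$. In $\{u>0\}$ we have $L(D_{s,\nu}u)\le Ct^2\le a/2$. On $\partial B_1$,
\[
D_{s,\nu}u\ge a(u-\kappa)-2C_0t\ge a(u-2\kappa)\ge a(u-\gamma|x-x_0|^2).
\]
So (1) follows from Lemma \ref{Barrier}.

For (2), let $x_0\in B_\rho$. If $u(x_0)<\kappa\rho^2/2$, then (1) gives
\[
\rho^{-1}\nu\cdot\nabla u(x_0)\ge-2C_0t/\rho\ge-c_1a\kappa/2,
\]
which is the desired inequality at $x_0/\rho$.

Suppose that $u(x_0)\ge\kappa\rho^2/2$. Choose a unit vector $e$ with $\nabla u(x_0)=|\nabla u(x_0)|e$, and let
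\[
c_2=\frac{\kappa}{4C_0},\qquad x_1=x_0+(\tfrac18-c_2\rho)e,\qquad U=B_{1/8}(x_1)\subset B_{1/2}.
\]
We may assume that $\Lambda\ge1$, so that $c_2\rho<1/16$. In $U$ we have $(x-x_0)\cdot e\ge-c_2\rho$ and $|x-x_0|\le1/4$. Since $|\nabla u(x_0)|\le C_0\rho$, inequality \eqref{Tangent} gives
\[
u\ge\tfrac14\kappa\rho^2-\delta-C_0t>0\quad\text{in }U,
\]
if $c_\rho$ is small. Consequently, for a universal $C$, the function
\[
w=D_{t,\nu}u+Ct^3(\tfrac1{64}-|x-x_1|^2)
\]
satisfies $w\ge au\ge0$ and $Lw\le0$ in $U$. By \eqref{Nondeg}, $w\ge ca$ on a ball of universal radius in $B_{1/12}(x_1)$. The weak Harnack inequality and Hopf's barrier then give $w\ge ca\dist(\cdot,\partial U)$ in $U$. As $\dist(x_0,\partial U)=c_2\rho$, we obtain
\[
\nu\cdot\nabla u(x_0)\ge ca\rho-Ct\ge\tfrac12ca\rho,
\]
with $c$ independent of $\rho$. Since $u_\rho\le C_0/2$ in $B_1$, this proves (2) with $c_1\le c/C_0$.
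\end{proof}

Because $c_1$ does not depend on $\rho$, the monotonicity deteriorates more slowly than the oscillation of the coefficients decays. This allows us to iterate.

\begin{prop}\label{Persist}
There are universal $r_0\le r_*$ and $c_3>0$ such that the following holds. Let $x_0\in\Gamma\cap B_{3/4}$ and $r\le r_0$. If $u_{x_0,r}$ is $(\nu,a)$-monotone and $t_r\le c_3a$, then
\[
u(x+s\nu)\ge u(x)\qquad\text{whenever }0<s\le rt_r\text{ and }|x-x_0|\le4s.
\]
\end{prop}

\begin{proof}
Fix $\rho\le1/20$ with $\rho^\beta\le c_1$, and let $c_3=c_\rho$. By Proposition \ref{Log}, we can choose $r_0$ such that $\delta(r)\le c_\rho$ and $t_r\le\rho^{1+\beta}$ for all $r\le r_0$.

Let $r_k=\rho^kr$ and $t_k=t_{r_k}$. Then $t_k\le c_3c_1^ka$. By induction, Lemma \ref{Mono} shows that $u_{x_0,r_k}$ is $(\nu,c_1^ka)$-monotone, and that $u(x+s\nu)\ge u(x)$ for $|x-x_0|<r_k/2$ and $s\in[r_kt_k^2,r_kt_k]$. These intervals cover $(0,rt_r]$, and on the $k$th interval $4s<r_k/2$.
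\end{proof}

\section{Approximation by unconstrained solutions: all strata}

In this section we compare $u\in\P(t)$ with the function obtained by removing the constraint in $B_1$. Let $h$ solve
\[
F(D^2h,x)=\chi_{\{u>0\}\cup B_1}\ \text{ in }B_{10},\qquad h=u\ \text{ on }\partial B_{10}.
\]
In particular $F(D^2h,x)=1$ in $B_1$. By ellipticity and \eqref{Sub}, the \textit{gap} $\psi=u-h$ satisfies
\begin{equation}\label{Gap}
\M^-(D^2\psi)\le0,\qquad L\psi\ge-\chi_{Z\cap B_1}\qquad\text{in }B_{10}.
\end{equation}
Thus $\psi\ge0$. We measure it in two ways,
\[
\sigma=\sup_{B_{10}}\psi,\qquad m=\inf_{B_1}\psi.
\]
The maximum principle and the weak Harnack inequality give
\begin{equation}\label{GapNorms}
\sigma\le C,\qquad\|\psi\|_{L^{\eps_0}(B_1)}\le Cm.
\end{equation}

The \textit{main result} of this section says that, at a singular point, $\sigma$ is controlled by the convexity defect and $m$ by its decrease.

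\begin{lem}\label{Key}
There is a universal $K$ such that, if $x_0\in\Sigma\cap B_{1/2}$ and $r\le r_0$, then the quantities associated with $u_{x_0,r}\in\P(t)$, $t=t_r$, satisfy
\begin{equation}\label{Depth}
\sigma\le K(\delta+t)
\end{equation}
and
\begin{equation}\label{Gain}
\delta(u_{x_0,r},t;1)\le\delta-m/K+Ct.
\end{equation}
\end{lem}

We prepare the proof with the three-point argument. A convex function increases along rays that start at one of its zeros. The next lemma shows that an almost convex solution behaves in this way, provided that the zero lies deep enough in the contact set.

\begin{lem}\label{Three}
There are universal $K_0$ and $c_4>0$ such that the following holds. If $u\in\P(t)$ and $\sigma\ge K_0(\delta+t)$, then $\varrho:=c_4\sigma\le1/2$, and there is $y\in\overline{B_1}$ such that
\[
\nu\cdot\nabla u\ge u-2C_0t^2\quad\text{in }B_\varrho,\qquad\text{for all }\nu\in B_\varrho(-y).
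\]
\end{lem}

\begin{proof}
The bound on $\varrho$ follows from \eqref{GapNorms} if $c_4$ is small.

By \eqref{Gap}, $\psi$ attains its maximum at some $y\in Z\cap\overline{B_1}$. Define
\[
V=h+\sigma=u+(\sigma-\psi).
\]
Then $V\ge0$, $V(y)=0$ and $F(D^2V,x)\le1$. In $B_{10}\setminus\overline{B_1}$, the function $\psi+\sigma(|x|^2-1)/99$ is an $L$-subsolution with boundary values at most $\sigma$. Hence
\begin{equation}\label{Lift}
V\ge u+\sigma/10\qquad\text{for }7/2\le|x|\le10.
\end{equation}

Fix $x_0\in B_\varrho$ and $\nu\in B_\varrho(-y)$. Let $z=y-x_0$, so that $|z|\le3/2$ and $|z+\nu|\le2\varrho$. In $B_5$ consider
\[
W(x)=V(x+z)-u(x)+D_{t^2,\nu}u(x).
\]
On $Z$ we have $W\ge0$. By \eqref{Translate} and \eqref{Differences}, $LW\le C_3t^2$ in $\{u>0\}$. For $x\in\partial B_5$, we use \eqref{Lift} and \eqref{Tangent} to get
\begin{align*}
W(x)&\ge\sigma/10+u(x+z)-u(x)+\nu\cdot\nabla u(x)-2C_0t^2\\
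&\ge\sigma/10+(z+\nu)\cdot\nabla u(x)-C(\delta+t)\\
&\ge\sigma/10-C\varrho-C(\delta+t).
\end{align*}
For $c_4$ small and $K_0$ large, this is at least $\sigma/20$, and hence at least $2C_3t^2\sup_{B_5}u$. Lemma \ref{Barrier} with $a=2C_3t^2$ gives $W(x_0)\ge0$. Since $V(x_0+z)=0$, this reads $D_{t^2,\nu}u(x_0)\ge u(x_0)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Key}]

\textit{Step 1: Proof of \eqref{Depth}.}

Suppose that $\sigma>K(\delta+t)$, with $K\ge K_0$. Let $\varrho$ and $y$ be given by Lemma \ref{Three} for $u_{x_0,r}$, and let $\N=B_\varrho(-y)$. Note that $\varrho\ge c_4Kt$.

Take any $x_1\in\Gamma\cap B_{r\varrho/2}(x_0)$ and let $\tilde u=u_{x_1,r\varrho/2}$. For $\nu\in\N$, Lemma \ref{Three} gives
\[
\nu\cdot\nabla\tilde u\ge\frac\varrho2\tilde u-\frac{4C_0t^2}{\varrho}\ge\frac\varrho2(\tilde u-\kappa)\quad\text{in }B_1,
\]
provided that $K$ is large. For large $K$ we also have $t_{r\varrho/2}\le t\le c_3\varrho/2$. So Proposition \ref{Persist} applies. There is $s_0>0$, independent of $x_1$, such that
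\begin{equation}\label{Cone}
u(x+s\nu)\ge u(x)\qquad\text{for }\nu\in\N,\ 0<s\le s_0,\ |x-x_1|\le4s.
\end{equation}

Taking $x=x_1-s\nu$ shows that $x_1-s\N\subset Z$. We also have $x_1+s\N\subset\{u>0\}$. Indeed, if $u(x_1+s\nu)=0$, then \eqref{Cone} forces $u$ to vanish on $x_1+s\nu-s\N$, which is a neighborhood of the free boundary point $x_1$.

Thus there is one truncated open cone whose translate to any free boundary point near $x_0$ lies in $\{u>0\}$, while the opposite cone lies in $Z$. It follows that $\{u>0\}$ is a Lipschitz epigraph near $x_0$. This contradicts $x_0\in\Sigma$.

\medskip
\textit{Step 2: Proof of \eqref{Gain}.}

This is the comparison from \cite[Lemma 5.1, Step 6]{SY1}. We write $u$ for $u_{x_0,r}$ and consider
\[
w=W_\xi+t-\psi/K.
\]
On $Z\cap B_{10}$ we have $w\ge\delta+t-\sigma/K\ge0$ by Step 1. On $\partial B_{10}$ we have $w\ge0$ because $\psi=0$. In $B_{10}\cap\{u>0\}$, \eqref{Differences} and \eqref{Gap} give $Lw\le Ct^2$. Hence $w\ge-Ct^2$ in $B_{10}$, and
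\[
\inf_{B_1}W_\xi\ge m/K-Ct.
\]
Since $m\le\sigma\le K(\delta+t)$, the right-hand side of \eqref{Gain} is non-negative. We conclude by \eqref{GainDef}.
\end{proof}

\section{Approximation by unconstrained solutions: the top stratum}

When the solution is close to a parabola in one variable, the defect decreases by a fixed factor. For smooth operators this is obtained in \cite{SY1} from the classification of frequencies in the thin obstacle problem. Here we only use that a disc in a hyperplane has positive capacity for every uniformly elliptic operator.

\begin{lem}\label{Fast}
For each $N\ge1$ there are $c_N\in(0,1)$ and $C_N$, depending on $N$ and on universal constants, with the following property. Let $u\in\P(t)$ satisfy \eqref{Depth} and \eqref{Gain}. Suppose that
\[
|h-p|\le N\delta\quad\text{in }B_{1/2}
\]
for some $p=\frac12\gamma'(x\cdot e)^2$ with $|e|=1$ and $F(D^2p,0)=1$. Then
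\[
\delta(u,t;1)\le(1-c_N)\delta+C_Nt.
\]
\end{lem}

\begin{proof}
Otherwise there are $u_j\in\P(t_j)$, with operators $F_j$ and polynomials $p_j$, that satisfy the hypotheses and
\begin{equation}\label{Contra}
\delta(u_j,t_j;1)>(1-1/j)\delta_j+jt_j.
\end{equation}
After rotations, $p_j=\frac12\gamma_j'x_d^2$, with $1/\Lambda\le\gamma_j'\le1/\lambda$. Let $H=\{x_d=0\}$.

\medskip
\textit{Step 1: Compactness.}

The left-hand side of \eqref{Contra} is at most $\delta_j$, so $t_j\le\delta_j/j^2$. Lemma \ref{Slow} then gives $\delta_j\to0$, and \eqref{Gain} gives $m_j/\delta_j\to0$. By \eqref{GapNorms},
\begin{equation}\label{Measure}
\psi_j/\delta_j\to0\quad\text{in }L^{\eps_0}(B_1).
\end{equation}
Define $\hat h_j=(h_j-p_j)/\delta_j$ and $\hat u_j=(u_j-p_j)/\delta_j$. These are bounded in $B_{1/2}$ by the hypothesis and \eqref{Depth}. The operators
\[
G_j(M,x)=\big(F_j(D^2p_j+\delta_jM,x)-1\big)/\delta_j
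\]
satisfy the assumptions of Theorem \ref{EK}, and $G_j(D^2\hat h_j,x)=0$ in $B_{1/2}$. So a subsequence of $\hat h_j$ converges in $C^2_{loc}(B_{1/2})$ to some $\hat h$.

On a compact subset of $B_{1/2}\setminus H$, we have $u_j\ge p_j-C\delta_j>0$ for large $j$. There $\hat u_j$ solves the same equation as $\hat h_j$. With \eqref{Measure}, this gives $\hat u_j\to\hat h$ in $C^2_{loc}(B_{1/2}\setminus H)$.

\medskip
\textit{Step 2: $\hat h\ge0$ on $H\cap B_{1/2}$.}

Suppose that $\hat h(z)<0$ at some $z\in H\cap B_{1/2}$. Since $u_j\ge0$ and $p_j=0$ on $H$, there are $\tau,c'>0$ such that, for large $j$,
\[
\psi_j\ge-h_j\ge c'\delta_j\quad\text{on }H\cap B_\tau(z).
\]
Let $z'=z-\frac\tau2e_d$ and $\Phi=|x-z'|^{-n}-\tau^{-n}$, with $n$ so large that $\M^-(D^2\Phi)\ge0$ away from $z'$. We may take $\tau$ small. The comparison principle in the cap $B_\tau(z')\cap\{x_d>0\}$ gives $\psi_j\ge c''\delta_j\Phi$ there, with $c''>0$ independent of $j$. This contradicts \eqref{Measure}.

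\medskip
\textit{Step 3: Improved convexity.}

Since $h_j(0)\le u_j(0)=0$, we have $\hat h(0)\le0$. By Step 2, the restriction of $\hat h$ to $H$ has a minimum at $0$. So we can choose a ball $U$ near $0$, with closure disjoint from $H$, in which $D^2\hat h\ge-\frac14I$ in the directions of $H$. Now
\[
D^2u_j/\delta_j=(\gamma_j'/\delta_j)\,e_d\otimes e_d+D^2\hat u_j,
\]
where $\gamma_j'/\delta_j\to\infty$ and $D^2\hat u_j\to D^2\hat h$ uniformly in $U$. Hence $D^2u_j\ge-\frac12\delta_jI$ in $U$ for large $j$.

As $t_j\to0$, we get $W_\xi\ge\delta_j/2$ for all $\xi$ on the concentric ball of half the radius. By \eqref{Spread} and \eqref{GainDef}, $\delta(u_j,t_j;1)\le(1-\bar c)\delta_j+Ct_j^2$, with $\bar c\in(0,1)$ independent of $j$. This contradicts \eqref{Contra}.
\end{proof}

\section{Iteration scheme and proof of main result}

We now sum the estimates of Sections 4 and 5 over the scales. Throughout this section $u$ is the solution in \eqref{Bounds}.

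\begin{prop}\label{Iteration}
For each $x_0\in\Sigma\cap B_{1/2}$ there is a homogeneous quadratic polynomial $p\ge0$ with $F(D^2p,x_0)=1$ such that
\[
|u(x_0+x)-p(x)|\le C|x|^2\,\big|\log|x|\big|^{-\eps}\qquad\text{for }|x|\le r_0/2.
\]
If $D^2p$ has rank one, the right-hand side can be replaced by $C|x|^{2+\alpha}$. The constants $C,\eps,\alpha$ are universal.
\end{prop}

\begin{proof}
We translate $x_0$ to the origin. Let $r_k=\rho^kr_0$, where $\rho\le1/20$ is a universal constant to be fixed in Step 2. Denote by $t_k,\delta_k,\sigma_k,m_k$ the quantities associated with $u_{0,r_k}$. Let $h_k$ be the corresponding unconstrained solution, scaled back to the original variables. Thus $F(D^2h_k,x)=1$ in $B_{r_k}$, and $0\le u-h_k\le\sigma_kr_k^2$ there.

\medskip
\textit{Step 1: The gaps are summable.}

By \eqref{Gain} and Lemma \ref{Step},
\begin{equation}\label{Telescope}
\delta_{k+1}\le\delta_k-m_k/K+C_\rho t_k^\theta.
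\end{equation}
Since $t_k$ decays geometrically and $\delta_k\ge0$, we get
\begin{equation}\label{SumM}
\sum_{j\ge k}m_j\le C_\rho(\delta_k+t_k^\theta).
\end{equation}
In $B_{r_{k+1}}$, the functions $h_k$ and $h_{k+1}$ solve the same equation. We apply Theorem \ref{WH}(2) to $\pm(h_{k+1}-h_k)$. Since $h_{k+1}-h_k=(u-h_k)-(u-h_{k+1})$, \eqref{GapNorms} gives
\begin{equation}\label{TwoH}
|h_{k+1}-h_k|\le C_\rho(m_k+m_{k+1})r_{k+1}^2\quad\text{in }B_{r_{k+1}/2}.
\end{equation}

\medskip
\textit{Step 2: Contraction.}

Among the polynomials $q$ of degree at most two with $F(D^2q,0)=1$, let $q_k$ minimize
\[
r_k^{-2}\sup_{B_{r_k/2}}|h_k-q|.
\]
Call the minimum $\eta_k$. Then $\eta_0\le C$.

The operator $G(M)=F(M+D^2q_k,0)-1$ is admissible, $G(0)=0$, and $|G(D^2(h_k-q_k))|\le t_k^4$ in $B_{r_k/2}$. Let $g$ solve $G(D^2g)=0$ in $B_{r_k/2}$ with $g=h_k-q_k$ on the boundary. By the maximum principle,
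\[
|g|\le\eta_kr_k^2,\qquad|h_k-q_k-g|\le Ct_k^4r_k^2.
\]
Let $T$ be the second order Taylor polynomial of $g$ at $0$. Then $F(D^2(q_k+T),0)=1$. By Theorem \ref{EK}, $|g-T|\le C\rho^{\alpha_1}\eta_kr_{k+1}^2$ in $B_{r_{k+1}/2}$, with $C$ independent of $\rho$.

We fix $\rho$ so that $C\rho^{\alpha_1}\le1/2$. From now on $C_\rho$ is universal. Using $q_k+T$ as a competitor at the next scale, together with \eqref{TwoH}, we find
\begin{equation}\label{Contract}
\eta_{k+1}\le\tfrac12\eta_k+C(m_k+m_{k+1}+t_k).
\end{equation}
By \eqref{Depth} and \eqref{Telescope}, this also gives
\begin{equation}\label{Contract2}
\eta_{k+1}\le\tfrac12\eta_k+C_4(\delta_k+t_k^\theta)
\end{equation}
for a universal $C_4\ge1$.

\medskip
\textit{Step 3: Convergence of the polynomials.}

Let $E_k=\eta_k+\delta_k+t_k^\theta$. Summing \eqref{Contract} and using \eqref{SumM}, we obtain
\[
\sum_{j\ge k}(\eta_j+m_j)\le CE_k.
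\]
By \eqref{TwoH}, $|q_{j+1}-q_j|\le C(\eta_j+\eta_{j+1}+m_j+m_{j+1})r_j^2$ in $B_{r_{j+1}/2}$. Hence, for $i=0,1,2$,
\[
|D^i(q_{j+1}-q_j)(0)|\le C(\eta_j+\eta_{j+1}+m_j+m_{j+1})\,r_j^{2-i}.
\]
So $q_k$ converges to a polynomial $p$ with $F(D^2p,0)=1$, and $|q_k-p|\le CE_kr_k^2$ in $B_{r_k}$. Together with \eqref{Depth}, this gives
\begin{equation}\label{Close}
|h_k-p|+|u-p|\le CE_kr_k^2\quad\text{in }B_{r_k/2}.
\end{equation}
Proposition \ref{Log} gives $\delta_k\le C(k+1)^{-\eps}$. By \eqref{Contract2}, the same bound holds for $\eta_k$, and hence for $E_k$. This proves the first estimate. Since $u\ge0$, $u(0)=0$ and $\nabla u(0)=0$, it also shows that $p$ is homogeneous and non-negative.

\medskip
\textit{Step 4: The top stratum.}

Suppose that $D^2p$ has rank one. Let $K_1=8C_4$. If
\begin{equation}\label{CaseA}
\eta_k+t_k^\theta\le K_1\delta_k,
\end{equation}
then \eqref{Close} allows us to apply Lemma \ref{Fast} to $u_{0,r_k}$ with a universal $N$. With Lemma \ref{Step}, we get
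\[
\delta_{k+1}\le(1-c_5)\delta_k+Ct_k^\theta
\]
for a universal $c_5\in(0,1)$. Define
\[
Y_k=\delta_k+\zeta\eta_k,\qquad\zeta=\frac{c_5}{2C_4}.
\]
If \eqref{CaseA} holds, then by \eqref{Contract2},
\[
Y_{k+1}\le(1-\tfrac12c_5)\delta_k+\tfrac12\zeta\eta_k+Ct_k^\theta.
\]
If \eqref{CaseA} fails, then $2C_4\delta_k\le\frac14(\eta_k+t_k^\theta)$. Now \eqref{Telescope} and \eqref{Contract2} give
\[
Y_{k+1}\le(1+\zeta C_4)\delta_k+\tfrac12\zeta\eta_k+Ct_k^\theta\le(1-\tfrac12c_5)\delta_k+\tfrac34\zeta\eta_k+Ct_k^\theta.
\]
In both cases $Y_{k+1}\le(1-c)Y_k+Ct_k^\theta$. Therefore $E_k\le Cr_k^\alpha$ for a universal $\alpha\in(0,1)$, and \eqref{Close} gives the second estimate.
\end{proof}

The passage from these rates to the covering manifolds follows Caffarelli \cite{C3}.

\begin{proof}[Proof of Theorem \ref{Main}]
By Section \ref{Normal}, it suffices to consider the solution in \eqref{Bounds}. The expansions are given by Proposition \ref{Iteration}, and $p_{x_0}\ne0$ because $F(0,x_0)=0$.

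Let $\omega(r)=|\log r|^{-\eps}$ for small $r$, and let $P_{x_0}=p_{x_0}(\cdot-x_0)$. Suppose that $x_0,x_1$ belong to the compact set $\Sigma\cap\overline{B_{1/4}}$ and that $r=|x_0-x_1|$ is small. Comparing both polynomials with $u$ gives $|P_{x_0}-P_{x_1}|\le Cr^2\omega(r)$ in $B_r(x_0)$. Hence
\[
|D^i(P_{x_0}-P_{x_1})(x_0)|\le Cr^{2-i}\omega(r),\qquad i=0,1,2.
\]
Whitney's extension theorem with a modulus of continuity \cite[Chapter VI]{St} provides $g\in C^2(\R^d)$ such that $D^2g$ has modulus $C\omega$, and
\[
\nabla g(x)=0,\qquad D^2g(x)=D^2p_x\qquad\text{for }x\in\Sigma\cap\overline{B_{1/4}}.
\]
At $x_0\in\Sigma^k$, there are $d-k$ components of $\nabla g$ with linearly independent gradients. By the implicit function theorem, their common zero set near $x_0$ is a $k$-dimensional $C^{1,\log^\eps}$-manifold. It contains the nearby points of $\Sigma^k$.

The map $x\mapsto D^2p_x$ is continuous on $\Sigma$ and never vanishes, so $\Sigma^{d-1}$ is relatively closed. The same argument on $\Sigma^{d-1}\cap\overline{B_{1/4}}$, with $\omega(r)=r^\alpha$, gives the $C^{1,\alpha}$-hypersurface.
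\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
At $x_0$ we have $v_2-(v_1-k_2)=k_1+k_2>0$. Hence $\B_2v_2=0$ near $x_0$. It follows that $v_2\in C^{1,\alpha_0}$ there, and Theorem \ref{EK}, after a rescaling, gives $v_2\in C^{2,\alpha_1}$ near $x_0$. Thus $v_1$ solves \eqref{Stop} near $x_0$ with the obstacle $v_2-k_1$, and \eqref{Assume} holds with a smaller $\alpha_0$.
\end{proof}

\end{document}
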